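\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\Zl{\overline{\mathbb Z}_\ell}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\Fl{\overline{\mathbb F}_\ell}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}
\def\Hom{\operatorname{Hom}}
\def\ind{\operatorname{ind}}
\def\Rep{\operatorname{Rep}}
\def\tr{\operatorname{tr}}
\def\sG{\mathsf G}
\def\sV{\mathsf V}
\def\sU{\mathsf U}
\def\sP{\mathsf P}
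\def\fd{\mathfrak d}
\def\fe{\mathfrak e}
\def\fZ{\mathfrak Z}

\title[The $\ell$-blocks of $p$-adic classical groups]{The $\ell$-blocks of $p$-adic classical groups\\ and the Bernstein centre modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an inner form of a classical group over a non-archimedean local field of odd residue characteristic $p$, and let $\ell\neq p$ be any prime. We give a complete and explicit set of invariants for the blocks of the category of smooth depth zero representations of $G$ over $\Zl$ and over $\Fl$. When $p$ does not divide the order of the Weyl group, this classifies the blocks in every depth. As an application, we disprove the expectation that the Bernstein centre commutes with reduction modulo $\ell$: it fails to do so for $\Sp_6(F)$, for every such field $F$ and every odd prime $\ell$ dividing $q^2+1$.
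\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$. By Bernstein's theorem \cite{Ber}, the blocks of the category of smooth complex representations of $G$ correspond to the inertial classes of supercuspidal supports. We call them \emph{Bernstein components}. Now fix a prime $\ell\neq p$. Congruences modulo $\ell$ glue Bernstein components together, and the resulting clusters are the \emph{$\ell$-blocks}, that is, the blocks over $\Zl$. Deciding which components are glued is the first question of the $\ell$-modular theory.

\subsection{}
The answer is known for general linear groups by Vign\'eras \cite{Vig} and Helm \cite{Helm}, for their inner forms by S\'echerre and Stevens \cite{SS}, and for banal $\ell$ by Dat, Helm, Kurinczuk and Moss \cite{DHKM2}. In these cases it is phrased in terms of supercuspidal supports modulo $\ell$. For symplectic groups such supports need not be unique \cite{Dat}, and the state of the art for classical groups is the following.
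\begin{enumerate}
\item Lanard \cite{Lan1,Lan2} decomposes the depth zero category by inertial parameters and a cohomological invariant. The factors are usually not blocks. In \cite{Lan3} he studies the unipotent $\ell$-blocks of simply connected groups, and lists them for $\Sp_{2n}$.
\item Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} decompose the whole category by endo-parameter. They identify the $\ell$-blocks with the connected components of a graph built from types, and deduce that the $\Zl$-blocks and the $\Fl$-blocks are in bijection. They do not compute the components of the graph.
\item Dat and Fintzen \cite{DF} reduce the problem to depth zero when $p$ does not divide the order of the Weyl group.
\end{enumerate}

\subsection{}
Our main result solves the remaining problem. Let $G$ be a symplectic, special orthogonal or unitary group, or a quaternionic form, with $p$ odd. We summarise the definitions of Sections \ref{sec:prelim}--\ref{sec:blocks}.

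A depth zero Bernstein component is described by a \emph{datum} $\fd$. The irreducible polynomials over the residue field fall into \emph{orbits} under duality, and $\fd$ records the number $r_O$ of general linear factors of the cuspidal support which belong to each orbit $O$. Some orbits have two \emph{ends}, and the others have none. To each end $\fe$ the datum attaches a \emph{charge} $x_\fe\in\frac14\mathbb Z_{\geq0}$, which sometimes carries a sign; the charges are the exponents of the parameters of the Hecke algebra. From these numbers one reads off a \emph{mass} for each $\ell$-regular orbit and a \emph{parity} for each of its ends.

For $\ell$ odd, each such end also has a length $m_\fe\in\frac12\mathbb Z_{>0}\cup\{\infty\}$, which does not depend on $\fd$. We call an end $\fe$ of $O$ \emph{frozen} if $m_\fe=\infty$, or if no $\ell$-singular polynomial over $O$ occurs in $\fd$ and
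\[
r_O+2x_{\fe'}\leq m_{\fe'}\qquad\text{for both ends $\fe'$ of $O$.}
\]

\begin{theorem}[Theorem \ref{thm:main}, Proposition \ref{prop:SO}]\label{thm:A}
Let $\ell\neq p$ be any prime. Two depth zero Bernstein components of $G$ lie in the same $\ell$-block if and only if
\begin{enumerate}
\item they have the same masses and the same parities; and
\item if $\ell$ is odd, they have the same central character at $-1$, the same frozen ends, and the same signed charge at each frozen end.
\end{enumerate}
For special orthogonal groups, data are taken up to a twist by the determinant and blocks up to conjugation by the full orthogonal group. We determine when such a conjugacy class contains two blocks.
\end{theorem}

Thus an $\ell$-block remembers each charge either completely or only through its parity, and a single inequality decides which. Together with \cite{DF}, this gives all the blocks.

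\begin{theorem}[Theorem \ref{thm:depth}]\label{thm:B}
Suppose that $p$ is odd and does not divide the order of the absolute Weyl group of $G$. Then the blocks of $\Rep_{\Zl}(G)$ and of $\Rep_{\Fl}(G)$ are classified by a wild inertia parameter, a class of embeddings of the associated twisted Levi subgroup, and the invariants of Theorem \ref{thm:A} and of \cite{Vig,SS} for the factors of that subgroup.
\end{theorem}

\subsection{}
Write $\fZ_R(G)_0$ for the centre of the category of depth zero representations over a ring $R$. The bijection between $\Zl$-blocks and $\Fl$-blocks says that the idempotents of $\fZ_{\Fl}(G)_0$ lift to characteristic zero. It has been expected that every element lifts, so that the centre commutes with reduction modulo $\ell$; see \cite[Remark 7.9]{HKSS}, which refers to \cite{DHKM1}. This holds for finite groups. Our classification produces blocks in which the congruences between Bernstein components form a closed cycle, and this is an obstruction.

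\begin{theorem}[Theorem \ref{thm:centre}]\label{thm:C}
Let $F$ have residue field of odd cardinality $q$, let $\ell$ be an odd prime dividing $q^2+1$, and let $G=\Sp_6(F)$. Then the natural map
\[
\fZ_{\W}(G)_0\otimes_{\W}\Fl\longrightarrow\fZ_{\Fl}(G)_0,\qquad \W=W(\Fl),
\]
is not surjective.
\end{theorem}

\subsection{}
The proof of Theorem \ref{thm:A} has two parts. The first is combinatorial. Starting from the results of Fong and Srinivasan \cite{FS1,FS2}, we move general linear factors between the vertices of the building and use them to lower every charge which is not frozen. One notion of symbol treats all classical types at once.

The second part concerns signs. The finite groups which occur have disconnected centre, or are disconnected, so the Fong--Srinivasan labels determine their characters only up to signs. We must label these signs coherently across all Harish-Chandra series, and decide which of them survive in a block. We do this with explicit central elements: weighted sums of reflections or of transvections.

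\subsection{}
Some cases remain open. We do not treat $p=2$ or exceptional groups. If $p$ is odd and divides the order of the Weyl group, our classification is unconditional only in depth zero. In positive depth it then depends on the hypothesis on beta extensions made in \cite[Theorem 7.15]{HKSS}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} describes the depth zero Bernstein components and reduces the problem to finite groups. Section \ref{sec:finite} recalls the characters and blocks of finite classical groups, and constructs the signs. In Section \ref{sec:blocks} we classify the $\ell$-blocks. Section \ref{sec:centre} proves Theorem \ref{thm:C}.

\subsection{Sources of the ideas}
Proposition \ref{prop:link} is essentially the depth zero case of \cite[Theorem 7.7]{HKSS}. The closest earlier work is \cite{Lan3}: for unipotent representations of $\Sp_{2n}(F)$, Theorem \ref{thm:A} recovers Lanard's list, and our use of cohooks extends his. Lemma \ref{lem:linear} is in substance part of the theory of linear primes of \cite{GHM,GH}; we include a short proof for the groups we need. Eigenvalues of Hecke operators are used to distinguish characters of finite classical groups in \cite{DVV,LSZ}, and this is the idea behind Lemma \ref{lem:alpha}.

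\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. A \emph{block} is a block over $\Zl$. It is determined by the Bernstein components which it contains. For the groups considered here, reduction modulo $\ell$ is a bijection onto the set of $\Fl$-blocks \cite[Corollary 7.10]{HKSS}.

\subsection{Classical groups and their inner forms}
Let $F/F_0$ be an extension of degree at most two of non-archimedean local fields of odd residue characteristic $p$. Let $D$ be either $F$ with its Galois involution over $F_0$, or, when $F=F_0$, a quaternion division algebra over $F$ with its main involution. Let $\varpi$ be a uniformizer of $D$, let $k$ be its residue field, and put $q=|k|$.

Let $V\neq0$ be a non-degenerate hermitian or skew-hermitian space over $D$, and $G^+$ its isometry group. If $G^+$ is an orthogonal group we let $G$ be the special orthogonal group. Otherwise we put $G=G^+$.

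Let $L$ be a lattice in $V$ whose dual satisfies $L\subseteq L^\#\subseteq L\varpi^{-1}$. The $k$-spaces $\sV_1=L^\#/L$ and $\sV_2=L\varpi^{-1}/L^\#$ carry non-degenerate forms. The stabilizer $K_L^+$ of $L$ in $G^+$ has a normal pro-$p$ subgroup $K_L^1$ with
\[
K_L^+/K_L^1=\sG(\sV_1)\times\sG(\sV_2),
\]
where $\sG(\sV)$ denotes the full isometry group of $\sV$. We put $K_L=K_L^+\cap G$. The depth zero category of $G$ is generated by the representations $\ind_{K_L^1}^G1$.

The Witt class of $\sV_i$ does not depend on $L$. We call it the $i$-th \emph{tower}. Every pair of spaces in the two towers with $\dim\sV_1+\dim\sV_2=\dim_DV$ occurs for some $L$. A tower is unitary, symplectic, odd orthogonal or even orthogonal. If $D=F$, both towers are unitary when $F/F_0$ is unramified quadratic, and neither is unitary otherwise. If $D\neq F$, exactly one tower is unitary.

\subsection{Cuspidal supports in a tower}
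Let $\mathcal P$ be the set of monic irreducible polynomials over $k$ other than $X$. Green's parametrization attaches to $P\in\mathcal P$ an irreducible cuspidal representation $\tau_P$ of $\GL_{\deg P}(k)$. In particular $\tau_{X-1}$ is the trivial character and $\tau_{X+1}$ is the quadratic character of $k^\times$.

Fix a tower. It defines an involution $P\mapsto P^*$ of $\mathcal P$, which acts on roots by $\xi\mapsto\xi^{-\sqrt q}$ if the tower is unitary and by $\xi\mapsto\xi^{-1}$ otherwise. For a totally isotropic subspace $Y$ of $\sV$, let $\sP_Y$ be its stabilizer in $\sG=\sG(\sV)$. Write $\sU_Y$ for the unipotent radical, $\GL(Y)\times\sG(\sV_0)$ for a Levi factor, and $R$ for Harish-Chandra induction. A representation is \emph{cuspidal} if it has no $\sU_Y$-fixed vector for any $Y\neq0$. With this convention the orthogonal group of a hyperbolic plane has no cuspidal representations.

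Every irreducible character $\chi$ of $\sG$ occurs in an induced character
\[
R\Big(\bigotimes_{\{P,P^*\}}\tau_P^{\otimes r_P}\otimes\rho\Big),
\]
where $\rho$ is an irreducible cuspidal character of a group in the same tower. The integers $r_P=r_{P^*}=r_P(\chi)$ and the character $\rho$ are unique. We call $\rho$ the \emph{cuspidal part} of $\chi$.

\subsection{Bernstein data}
Let $*_1,*_2$ be the involutions of $\mathcal P$ defined by the two towers. They commute, and they are equal if $D=F$. An \emph{orbit} is an orbit $O$ in $\mathcal P$ of the group they generate; its \emph{degree} is the degree of its members. An \emph{end} of $O$ is a pair $\fe=(i,P)$ with $P\in O$ and $P^{*_i}=P$. An orbit has either two ends or none.

\begin{definition}
A \emph{datum} is a triple $\fd=(\rho_1,\rho_2,(r_O)_O)$. Here $\rho_i$ is an irreducible cuspidal character of a group $\sG(\sV_{0,i})$ in the $i$-th tower, and the $r_O$ are non-negative integers with
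\[
\dim\sV_{0,1}+\dim\sV_{0,2}+2\sum_Or_O\deg O=\dim_DV.
\]
\end{definition}

An irreducible character $\chi_1\otimes\chi_2$ of $K_L^+/K_L^1$ defines a datum $\fd(\chi_1,\chi_2)$: take the cuspidal parts of $\chi_1$ and $\chi_2$, and let $r_O$ be the total number of factors $\tau_P$, with $P\in O$, in their cuspidal supports. Every datum arises in this way. Moreover, for each $O$ we may put all $r_O$ factors into whichever of $\chi_1,\chi_2$ we choose, as copies of $\tau_P$ for whichever $P\in O$ we choose.

We use the following form of the depth zero classification of Morris \cite{Mor} and Moy--Prasad \cite{MP}; see also \cite[Section 3]{LS}. If $G=G^+$, the depth zero Bernstein components are in bijection with the data, and $\ind_{K_L}^G(\chi_1\otimes\chi_2)$ lies in the component $\fd(\chi_1,\chi_2)$. If $G\neq G^+$, put $\fd\otimes\det=(\rho_1\otimes\det,\rho_2\otimes\det,(r_O)_O)$. Then the $G^+$-orbits of components are in bijection with the sets $\{\fd,\fd\otimes\det\}$, and each irreducible constituent of $(\chi_1\otimes\chi_2)|_{K_L}$ induces into a single component in the orbit of $\fd(\chi_1,\chi_2)$.

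\begin{definition}
We say that $\fd(\chi_1,\chi_2)$ and $\fd(\chi_1',\chi_2')$ are \emph{linked} if, for $i=1,2$, the characters $\chi_i$ and $\chi_i'$ lie in the same $\ell$-block of $\sG(\sV_i)$. We write $\sim$ for the equivalence relation which this generates.
\end{definition}

\begin{proposition}\label{prop:link}
If $G=G^+$, the components $\fd$ and $\fd'$ lie in the same block if and only if $\fd'\sim\fd$. If $G\neq G^+$, they lie in $G^+$-conjugate blocks if and only if $\fd'\sim\fd$ or $\fd'\sim\fd\otimes\det$.
\end{proposition}

\begin{proof}
Put $\sG_L=K_L/K_L^1$. An idempotent of the centre over $\Zl$ acts by $0$ or $1$ on $\ind_{K_L}^G\chi$, for each irreducible character $\chi$ of $\sG_L$. It therefore acts on $\ind_{K_L^1}^G\Zl$ through a central idempotent of $\Ql[\sG_L]$. Evaluating on the characteristic function of $K_L^1$ shows that this idempotent lies in $\Zl[\sG_L]$. So it is constant on each $\ell$-block of $\sG_L$.

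Conversely, take a set of components which is closed under the relation of meeting a common $\ell$-block of some $\sG_L$. It splits the projective generator $\bigoplus_L\ind_{K_L^1}^G\Zl$ into two summands. There is no non-zero morphism between them, since they are torsion free and share no Bernstein component. Hence the set is a union of blocks.

This proves the first assertion. For the second, $\sG_L$ has index two in $K_L^+/K_L^1$. By Clifford theory, the orbits of $\ell$-blocks of $\sG_L$ under conjugation correspond to the orbits of $\ell$-blocks of $K_L^+/K_L^1$ under twisting by $\det$.
\end{proof}

\section{Finite classical groups}\label{sec:finite}

Throughout this section we fix a tower, a space $\sV$ in it, and $\sG=\sG(\sV)$.

\subsection{Symbols}
A self-dual polynomial $P=P^*$ has
\begin{itemize}
\item \emph{type A} if the tower is unitary or $P\neq X\pm1$;
\item \emph{type B} if $P=X\pm1$ and the tower is odd orthogonal, or if $P=X-1$ and the tower is symplectic;
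\item \emph{type D} otherwise.
\end{itemize}
Each type has a set of \emph{charges} $x$, with least element $x_0$, and a \emph{parity} $\nu(x)\in\mathbb Z/2\mathbb Z$:
\[
\begin{array}{c|c|c|c}
\text{type}&\text{charges}&x_0&\nu(x)\\ \hline
\text{A}&\frac14,\frac34,\frac54,\dots&\frac14&2(x^2-x_0^2)\\[2pt]
\text{B}&\frac12,\frac32,\frac52,\dots&\frac12&0\\[2pt]
\text{D}&0,1,2,\dots&0&x
\end{array}
\]
In each type, a charge $x\leq1$ is determined by its parity.

A \emph{bead set of charge $y$} is a set $\{y+\mu_j-j+\frac12:j\geq1\}$, where $\mu$ is a partition; it has $|\mu|$ \emph{boxes}. A \emph{symbol of charge $x$} is an unordered pair $\{A,B\}$ of bead sets of charges $x$ and $-x$. If it has $r$ boxes in all, its \emph{mass} is $x^2-x_0^2+r$. In types B and D these are Lusztig's symbols of defect $2x$, and the mass is the rank. In type A, the set $2(A\cup B)$ is the $\beta$-set of a partition whose size is twice the mass, and $x$ records the $2$-core of that partition.

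Let $m>0$ with $m\in2x_0+\mathbb Z$. An \emph{$m$-cohook} is a bead $a$ in one of the two sets such that $a-m$ is not in the other. To remove it, delete $a$ from the first set and insert $a-m$ in the second. In type A this is the removal of a rim hook of odd length $2m$.

\begin{lemma}\label{lem:symbols}
Removing an $m$-cohook lowers the mass by $m$. Let $x$ be a charge and $r\geq0$.
\begin{enumerate}
\item If a symbol of charge $x$ with $r$ boxes has an $m$-cohook, then $r+2x>m$.
\item If $r+2x>m$, there is a symbol $\lambda$ of charge $x$ with $r$ boxes, and an $m$-cohook of $\lambda$ whose removal leaves a symbol $\lambda'$ of charge $|x-1|$.
\item If also $x\geq1$, then $\lambda'$ can be obtained by removing an $m$-cohook from a symbol of charge $|x-2|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a bead set of charge $y$ with $s$ boxes the energy $y^2/2+s$. Inserting a bead at $a$ raises the energy by $a$. The total energy of a symbol is $x^2+r$, which gives the first assertion.

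After removing a cohook the two charges are $\pm(x-1)$ or $\pm(x+1)$. Hence $x^2+r-m\geq(x-1)^2$, and (1) follows.

For (2), let $A$ correspond to the partition $(r)$ and $B$ to the empty partition. The largest bead of $A$ is $a=x+r-\frac12$, and $a-m$ exceeds the largest bead $-x-\frac12$ of $B$.

For (3), write $\lambda'=\{A',B'\}$ with charges $x-1$ and $1-x$. The bead set $A'+m$ has charge $x-1+m>1-x$, so it is not contained in $B'$. Choose $a\in A'$ with $a+m\notin B'$, and move $a$ to the position $a+m$ of $B'$.
\end{proof}

\subsection{Characters and blocks}
If the tower is symplectic or even orthogonal, let $\delta$ be conjugation by a similitude whose multiplier is not a square. Let $\Sigma$ be the elementary abelian $2$-group generated by $\delta$, when it is defined, and by twisting by $\det$, when the tower is orthogonal. This group permutes the characters and the $\ell$-blocks of $\sG$. It commutes with Harish-Chandra induction, acting only on the cuspidal part.

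The next two theorems are usually stated for unitary groups, odd special orthogonal groups and connected similitude groups. Passing to isometry groups by Clifford theory replaces characters and blocks by their $\Sigma$-orbits.

\begin{theorem}[Lusztig \cite{Lus}; see also \cite{AMR} and {\cite[Section 7]{LS}}]\label{thm:chars}
The $\Sigma$-orbits of irreducible characters $\chi$ of $\sG$ are in bijection with the families $(\lambda_P)$, indexed by the sets $\{P,P^*\}$, of the following kind. If $P\neq P^*$, then $\lambda_P$ is a partition, of size $N_P$. If $P=P^*$, then $\lambda_P$ is a symbol of the type of $P$, of mass $N_P$ and charge $x_P$. We require that
\[
2\sum_{\{P,P^*\}}N_P\deg P=\begin{cases}\dim\sV-1&\text{if the tower is odd orthogonal,}\\ \dim\sV&\text{otherwise,}\end{cases}
\]
and, in an even orthogonal tower, that $\sum_P\nu(x_P)=0$ if and only if $\sV$ is split. Moreover:
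\begin{enumerate}
\item $\lambda_P$ has $r_P(\chi)$ boxes, and the cuspidal part of $\chi$ has the same charges as $\chi$. The character of the relative Weyl group attached to $\chi$ is given by the partitions underlying the $\lambda_P$.
\item If $\rho$ is cuspidal and $P=P^*$, then $R(\tau_P\otimes\rho)$ has two irreducible constituents, and the ratio of their degrees is $q^{2x_P\deg P}$.
\item In a symplectic or even orthogonal tower, the $\Sigma$-orbit of a cuspidal character has $2^j$ elements, where $j$ is the number of $P$ of type D with $x_P\neq0$.
\end{enumerate}
\end{theorem}

Call $P$ \emph{$\ell$-regular} if its roots have order prime to $\ell$, and \emph{$\ell$-singular} otherwise. A polynomial $Q$ lies \emph{over} an $\ell$-regular polynomial $P$ if the $\ell$-regular parts of its roots are roots of $P$. For $\ell$-regular $P$ put
\[
M_P(\chi)=\sum_{\{Q,Q^*\}}N_Q\,\frac{\deg Q}{\deg P},
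\]
the sum being over the pairs which lie over $\{P,P^*\}$. If $P=P^*$ has type A or D, put $\pi_P(\chi)=\sum\nu(x_Q)$, the sum being over the self-dual $Q$ which lie over $P$. In type B put $\pi_P(\chi)=0$. These numbers record the $\ell$-regular part of the semisimple label of $\chi$: its characteristic polynomial, and the Witt types of its eigenspaces. They determine the two conditions in Theorem \ref{thm:chars}. We call $\chi$ \emph{$\ell$-regular} if $N_Q=0$ for all $\ell$-singular $Q$.

Suppose that $\ell$ is odd and $P$ is $\ell$-regular. If $P=P^*$, put
\[
m_P=\min\{m\in2x_0+\mathbb Z:\ m>0,\ \ell\text{ divides }q^{m\deg P}+1\},
\]
with $m_P=\infty$ if the set is empty. (In type A the integer $q^{\deg P}$ is a square.) Let $e_P$ be the order of $q^{\deg P}$ modulo $\ell$. If $m_P$ is finite then $e_P=2m_P$.

We define the \emph{core} of $\lambda_P$ as follows. If $P=P^*$ and $m_P$ is finite, remove $m_P$-cohooks for as long as possible. In all other cases, remove ordinary $e_P$-hooks from the underlying partitions for as long as possible; this does not change the charge.

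\begin{theorem}[Fong--Srinivasan \cite{FS1,FS2}; {\cite[Theorem 21.14]{CE}} for $\ell=2$]\label{thm:FS}
Every $\ell$-block of $\sG$ contains an $\ell$-regular character.
\begin{enumerate}
\item Let $\ell$ be odd. Two irreducible characters lie in $\Sigma$-conjugate $\ell$-blocks if and only if, for every $\ell$-regular $P$, they have the same $M_P$, the same $\pi_P$ and the same core at $P$.
\item Let $\ell=2$. Two irreducible characters lie in the same $2$-block if and only if, for every $2$-regular $P$, they have the same $M_P$ and the same $\pi_P$.
\end{enumerate}
\end{theorem}

For $\ell$ odd, we say that $\chi$ has \emph{weight zero} at $P$ if the core of $\lambda_P$ has mass (or size) $M_P(\chi)$. Equivalently, $\lambda_P$ is its own core and $N_Q=0$ for all $\ell$-singular $Q$ over $P$. In that case every character in the block of $\chi$ has weight zero at $P$, with the same $\lambda_P$.

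\subsection{Signed charges}\label{ss:signs}
Let $P$ have type D. Thus $\sV$ is symplectic or orthogonal of dimension $2n$, and $P=X\pm1$. Put $\zeta=\tau_P$; in the symplectic case it is the quadratic character. We define a central element $z=z_{P,\sV}$ of $\mathbb Z[\sG]$.

If $\sV$ is orthogonal, with quadratic form $\mathsf q$, let $z=\sum\zeta(\mathsf q(v))\,s_v$, the sum being over the reflections $s_v$. If $\sV$ is symplectic, let $z=\sum\zeta(b)\,t_{v,b}$, the sum being over the non-trivial transvections $t_{v,b}:w\mapsto w+b\langle w,v\rangle v$. Let $\omega_\chi$ be the central character of $\chi$ on the group algebra, and put
\[
\alpha_P(\chi)=q^{-n}\omega_\chi(z).
\]
Put $\kappa=1$ in the orthogonal case. In the symplectic case fix $\kappa$ with $\kappa^2=\zeta(-1)q$.

\begin{lemma}\label{lem:alpha}
\begin{enumerate}
\item If $\chi$ occurs in $R(\tau\otimes\chi_0)$, where $\tau\neq\zeta$ is an irreducible cuspidal representation of a general linear group, then $\alpha_P(\chi)=\alpha_P(\chi_0)$.
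\item If $\rho$ is cuspidal, of charge $x$ at $P$, then $\alpha_P(\rho)=\pm\kappa\,(q^x-q^{-x})/(q-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite group $H$ we write $e_H$ for the averaging idempotent. For an irreducible character $\tau$ we write $e_\tau$ for the central idempotent. If $Y=ky$ is a line, we choose an isotropic $y'$ orthogonal to $\sV_0$ which pairs to $1$ with $y$. We let $h(a)\in\GL(Y)$ be multiplication by $a$, and we let $t$ be the isometry which fixes $\sV_0$ pointwise and sends $y$ to $y'$ and $y'$ to $\pm y$.

(1) Let $\tau$ be a representation of $\GL(Y)$, put $d=\dim Y$ and $\sU=\sU_Y$, and consider the action of $e_\tau e_\sU\,z\,e_\sU e_\tau$ on $\chi$. We divide the terms of $z$ according to the position of $v$.

The terms with $v\in Y^\perp$ lie in $\sP_Y$. Each reflection or non-trivial transvection of $\sV_0$ is the image of $q^d$ of them, with the same weight. The remaining ones are transvections with $v\in Y$; they lie in $\sU$ and their weights add up to zero. So these terms contribute $q^dz_{P,\sV_0}$. It suffices to show that the other terms contribute zero.

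Let $g$ be a term with $v\notin Y^\perp$. Then $Y_1=Y\cap gY=Y\cap gY^\perp$ is the hyperplane $Y\cap v^\perp$. The image of $\sP_Y\cap g\sU g^{-1}$ in the Levi factor contains the unipotent radical $\Hom(Y/Y_1,Y_1)$ of a parabolic subgroup of $\GL(Y)$. If $d\geq2$ this radical is non-trivial, so $e_\tau e_\sU\,g\,e_\sU=0$ by the cuspidality of $\tau$.

Now let $d=1$. In the orthogonal case, conjugation by $\sU$ carries $s_v$ to $s_{y'+by}=h(-b)t$, where $v$ is normalized to have $y'$-coordinate $1$ and $b=\mathsf q(v)$. In the symplectic case it carries $t_{v,b}$ to $t_{y',b}$, which lies in $\sU h(\pm b^{-1})t\,\sU$. In both cases each $b\in k^\times$ occurs equally often. The contribution is therefore a multiple of $e_\tau\sum_b\zeta(b)h(b)\,e_\sU te_\sU$, which is zero because $\tau\neq\zeta$.

(2) Let $\sV'=ky\oplus\sV\oplus ky'$, and let $\sU=\sU_{ky}\subset\sG(\sV')$. This group has order $q^{2n}$ in the orthogonal case and $q^{2n+1}$ in the symplectic case. Put $e=e_\sU e_\zeta e_\rho$ and $T=ete$. Then $T$ commutes with $\sG$, and it defines a non-scalar endomorphism of $R(\zeta\otimes\rho)$. We have
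\[
T^2=\frac{\zeta(t^2)}{|\sU|}\sum_{u\in t\sU t^{-1}}eue .
\]
Write $uy=y+v+ay'$ with $v\in\sV$. In the orthogonal case $v$ is arbitrary and $a=-\mathsf q(v)$. In the symplectic case $v$ and $a$ are both arbitrary.

The term $u=1$ contributes $e$. If $a=0$ and $v\neq0$, then $eue=0$, because $\rho$ has no vectors fixed by $\sU_{kv}$. If $a\neq0$, Gaussian elimination gives $u\in\sU\,h(\pm a^{-1})\,t\,g\,\sU$, with $g=s_v$ in the orthogonal case and $g=t_{v,\pm1/a}$ in the symplectic case. The signs do not depend on $u$. Each reflection or non-trivial transvection arises $q-1$ times, and the terms with $v=0$ cancel. Hence
\[
T^2=\frac{\zeta(t^2)}{|\sU|}\big(e\pm(q-1)\,\omega_\rho(z)\,T\big).
\]

Let $\theta',\theta''$ be the eigenvalues of $T$ on the two constituents of $R(\zeta\otimes\rho)$. The trace of $T$ is zero, since $t\notin\sP_{ky}$. So Theorem \ref{thm:chars}(2) gives $\theta'/\theta''=-q^{\pm2x}$, and thus $(\theta'+\theta'')^2=-\theta'\theta''(q^x-q^{-x})^2$. Comparing with the quadratic relation, we find
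\[
(q-1)^2\,\omega_\rho(z)^2=\zeta(t^2)\,|\sU|\,(q^x-q^{-x})^2=\kappa^2q^{2n}(q^x-q^{-x})^2.\qedhere
\]
\end{proof}

\begin{definition}
Let $P$ have type D and let $\rho$ be cuspidal. The \emph{signed charge} of $\rho$ at $P$ is the integer $c_P=\pm x_P$ with $\alpha_P(\rho)=\kappa(q^{c_P}-q^{-c_P})/(q-1)$. The signed charge of any irreducible character is that of its cuspidal part. In types A and B we put $c_P=x_P$.
\end{definition}

The operation $\delta$ fixes $z_{X-1}$ and negates $z_{X+1}$, and twisting by $\det$ negates both. For $P$ of type D we define the \emph{flip} $\sigma_P\in\Sigma$ by $\sigma_{X+1}=\delta$ and $\sigma_{X-1}=\delta\cdot\det$. It negates $c_P$ and preserves all other signed charges. In a symplectic or even orthogonal tower the flips form a basis of $\Sigma$. By Theorem \ref{thm:chars}(3), a cuspidal character in such a tower is determined by its signed charges. In particular:
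\begin{equation}\label{eq:flip}
\text{$\sigma_P$ fixes a cuspidal character $\rho$ if and only if $x_P(\rho)=0$.}
\end{equation}

\subsection{Signed charges and blocks}
In this subsection $\ell$ is odd.

\begin{lemma}\label{lem:linear}
Suppose that the tower is symplectic or orthogonal, and that $q$ has odd order modulo $\ell$. Then two characters in the same $\ell$-block of $\sG$ have the same cuspidal part.
\end{lemma}

\begin{proof}
We first show that every cuspidal $\Fl[\sG]$-module $S$ is projective. By Chouinard's theorem \cite{Cho}, it suffices to show that $S$ is projective over every elementary abelian $\ell$-subgroup $E$. We use induction on $|E|$, and may assume $E\neq1$.

Since $-1$ is not a power of $q$ modulo $\ell$, no non-trivial simple $k[E]$-module is self-dual. Choose one member of each dual pair, and let $Y\neq0$ be the sum of the corresponding isotypic components of $\sV$. Then $Y$ is totally isotropic, and $E$ normalizes $\sU_Y$. The $E$-composition factors of $\sU_Y$ occur in $Y\otimes\sV^E$ or in $Y\otimes Y$, so $E$ fixes no non-trivial element of $\sU_Y$. By the Glauberman correspondence \cite[Theorem 13.1]{Isa}, it fixes no non-trivial irreducible character of $\sU_Y$.

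As $S$ is cuspidal, $E$ permutes the $\sU_Y$-isotypic components of $S$ with proper stabilizers. So $S|_E$ is a sum of modules induced from direct summands of the restrictions of $S$ to proper subgroups of $E$. These are projective by induction.

Now let $S$ be any simple $\Fl[\sG]$-module, and choose $Y$ maximal with $S^{\sU_Y}\neq0$. Then $S^{\sU_Y}$ is cuspidal over $\sG(\sV_0)$. By the first part it contains the reduction of a cuspidal character $\rho$ of defect zero. Hence $S$ is a quotient of the projective module $R(\Zl[\GL(Y)]\otimes\rho)$, all of whose ordinary constituents have cuspidal part $\rho$. So the constituents of each indecomposable projective module share their cuspidal part, and the same follows for blocks.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $P$ have type D with $m_P<\infty$. Suppose that $\chi$ has weight zero at $P$, and that $2x_P\leq m_P$. Then $c_P$ is constant on the $\ell$-block of $\chi$.
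\end{lemma}

\begin{proof}
Let $b$ be the block. All its characters have the same symbol at $P$, of charge $x$ with $r$ boxes. We may assume $x>0$. The order of $q$ modulo $\ell$ is $2m_P$, so $\ell$ divides neither $q-1$ nor $q^{2x}-1$.

Let $\mathcal E$ be Harish-Chandra restriction to $\GL_1(k)^r\times\sG(\sV_0)$, followed by projection onto the character $\tau_P^{\otimes r}$. The relative Weyl group of each $\chi\in b$ has a direct factor of type $B_r$ attached to $P$. The character of this factor is the same for all $\chi\in b$; let $f$ be its degree. By the comparison theorem of Howlett and Lehrer \cite{HL}, we have $\mathcal E\chi=f\chi_0$. Here $\chi_0$ is irreducible, it has the same cuspidal part as $\chi$, it satisfies $r_P(\chi_0)=0$, and the map $\chi\mapsto\chi_0$ is injective on $b$. Thus $f^{-1}\mathcal E$ is an isometry on the span of $b$.

For a class function $\varphi$, let $\varphi^\circ$ be its restriction to the $\ell$-regular elements, extended by zero. Harish-Chandra restriction commutes with $\varphi\mapsto\varphi^\circ$, and so does $\mathcal E$, because $\ell\nmid q-1$. For $\chi\in b$ the function $\chi^\circ$ lies in the span of $b$. Therefore
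\[
\langle\chi_0^\circ,\chi_0'\rangle=\langle\chi^\circ,\chi'\rangle\qquad(\chi,\chi'\in b).
\]
Blocks are the connected components of the relation $\langle\chi^\circ,\chi'\rangle\neq0$, by \cite[Theorem 3.19]{Nav}. So all the $\chi_0$ lie in one block, and the numbers $\alpha_P(\chi_0)$ are congruent modulo the maximal ideal of $\Zl$.

By Lemma \ref{lem:alpha}(1), applied repeatedly, $\alpha_P(\chi_0)=\kappa(q^c-q^{-c})/(q-1)$ with $c=c_P(\chi)=\pm x$. This is a unit, and $\ell$ is odd, so its residue determines the sign of $c$.
\end{proof}

\section{The block decomposition}\label{sec:blocks}

\subsection{The invariants}
We return to $G$. An end $\fe=(i,P)$ has the type of $P$ in the $i$-th tower. If $\ell$ is odd and $P$ is $\ell$-regular, it also has the length $m_\fe=m_P$. We note that
\begin{equation}\label{eq:equalm}
\text{if both ends of an orbit have finite length, then the two lengths are equal.}
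\end{equation}
This is clear if both ends have type A, or if neither does. Otherwise $D\neq F$ and the orbit is $\{X\pm1\}$. Then $-1$ would be both an odd and an even power of $\sqrt q$ modulo $\ell$, which is impossible.

Let $\fd=(\rho_1,\rho_2,(r_O)_O)$ be a datum. For an end $\fe=(i,P)$ we write $x_\fe=x_P(\rho_i)$ and $c_\fe=c_P(\rho_i)$. For an orbit $O$ we put
\[
N_O=r_O+\sum_{\fe\text{ an end of }O}(x_\fe^2-x_0^2),
\]
where $x_0$ is the least charge for the type of $\fe$. We call $\fd$ \emph{$\ell$-regular} if $N_O=0$ for every $\ell$-singular orbit.

\begin{definition}\label{def:inv}
Let $O$ be an $\ell$-regular orbit, and $\fe=(i,P)$ an end of $O$.
\begin{enumerate}
\item The \emph{mass} of $O$ is $M_O=\sum N_{O'}\deg O'/\deg O$, summed over the orbits $O'$ which lie over $O$. The \emph{parity} of $\fe$ is $\pi_\fe=\pi_P(\rho_i)$.
\item Let $\ell$ be odd. The orbit $O$ is \emph{rigid} if $M_O=N_O$ and $r_O+2x_{\fe'}\leq m_{\fe'}$ for both ends $\fe'$ of $O$. The end $\fe$ is \emph{frozen} if $m_\fe=\infty$ or $O$ is rigid, and \emph{active} otherwise.
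\item The \emph{central sign} $\omega$ of $\fd=\fd(\chi_1,\chi_2)$ is the scalar by which $-1\in G^+$ acts on $\chi_1\otimes\chi_2$. It depends only on $\fd$.
\end{enumerate}
The \emph{$\ell$-invariant} of $\fd$ consists of the masses $M_O$ and the parities $\pi_\fe$. If $\ell$ is odd, it also includes $\omega$, the set of frozen ends, and the signed charges $c_\fe$ at the frozen ends.
\end{definition}

\begin{theorem}\label{thm:main}
If $G=G^+$, two depth zero Bernstein components lie in the same block if and only if their data have the same $\ell$-invariant. If $G\neq G^+$, they lie in $G^+$-conjugate blocks if and only if they can be represented by data with the same $\ell$-invariant.
\end{theorem}

By Proposition \ref{prop:link}, the theorem follows from Propositions \ref{prop:constant} and \ref{prop:connect} below.

\subsection{The invariants are constant on blocks}

\begin{proposition}\label{prop:constant}
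Linked data have the same $\ell$-invariant.
\end{proposition}

\begin{proof}
Let $\fd=\fd(\chi_1,\chi_2)$ and $\fd'=\fd(\chi_1',\chi_2')$, with $\chi_i$ and $\chi_i'$ in the same block. The mass $M_O$ is the sum of the $M_P(\chi_i)$ over $i=1,2$ and over the sets $\{P,P^{*_i}\}\subseteq O$. Also $\pi_{(i,P)}=\pi_P(\chi_i)$. So masses and parities agree, by Theorem \ref{thm:FS}. This finishes the case $\ell=2$. Let $\ell$ be odd. Then $\omega$ agrees, because $-1$ is central of order prime to $\ell$.

Let $\fe=(i,P)$ be an end with $m_\fe=\infty$. Then $x_\fe$ is the charge of the core at $P$, so it is the same for $\fd$ and $\fd'$. If $\fe$ has type D, then $q$ has odd order modulo $\ell$, and $c_\fe$ agrees by Lemma \ref{lem:linear}.

Now let $O$ be an orbit with an end of finite length $m$, and suppose that $O$ is rigid for $\fd$. We claim that $\chi_1$ and $\chi_2$ have weight zero at every $P\in O$. No $\ell$-singular polynomial over $O$ occurs, since $M_O=N_O$. If $(i,P)$ is an end of finite length, then $\lambda_P(\chi_i)$ has no cohook, by Lemma \ref{lem:symbols}(1). In all other cases $\lambda_P(\chi_i)$ has at most $r_O\leq m<2m=e_P$ boxes, so it has no $e_P$-hook. This proves the claim.

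It follows that $\chi_i'$ has weight zero at each $P\in O$, with the same $\lambda_P$ as $\chi_i$. So $\fd'$ has the same $r_O$ and the same charges at the ends of $O$, and $O$ is rigid for $\fd'$. The signed charges at the ends of finite length agree by Lemma \ref{lem:rigid}. By symmetry, $\fd$ and $\fd'$ have the same frozen ends.
\end{proof}

\subsection{Linking}

\begin{proposition}\label{prop:connect}
Suppose that $\fd$ and $\fd'$ have the same $\ell$-invariant. Then $\fd'\sim\fd$, or else $G\neq G^+$ and $\fd'\sim\fd\otimes\det$.
\end{proposition}

\begin{proof}
Let $\Sigma_1$ and $\Sigma_2$ be the groups attached to the two towers. The abelian group $\Sigma_1\times\Sigma_2$ acts on data and preserves linking, so it permutes the equivalence classes. By Theorem \ref{thm:chars}, two data with the same $r_O$ and the same charges $x_\fe$ lie in the same orbit of this group.

\emph{The case $\ell=2$.} Write $\fd=\fd(\chi_1,\chi_2)$. By Theorem \ref{thm:FS}(2), the block of $\chi_i$ contains a $2$-regular character all of whose charges are at most $1$. Indeed, at each $2$-regular $P$ take a partition of size $M_P$, or a symbol of mass $M_P$ whose charge is the one of parity $\pi_P$ which is at most $1$. In the resulting datum the charges are determined by the parities, and then the $r_O$ are determined by the masses. The same applies to $\fd'$. Finally, $\Sigma_i$ fixes every $2$-block, so $\fd'\sim\fd$.

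From now on $\ell$ is odd. Call a datum \emph{reduced} if it is $\ell$-regular and its charges at all active ends are at most $1$.

\emph{Step 1: every datum is equivalent to a reduced one.} By the first assertion of Theorem \ref{thm:FS}, we may assume that $\fd$ is $\ell$-regular. Suppose that an orbit $O$ has an active end of charge greater than $1$. Among the ends of $O$ of finite length choose one, $\fe=(i,P)$, of largest charge $x>1$. Since $O$ is not rigid, \eqref{eq:equalm} gives $r_O+2x>m_\fe$.

Write $\fd=\fd(\chi_1,\chi_2)$, with all $r_O$ factors placed in $\chi_i$ as copies of $\tau_P$. Within its Harish-Chandra series we may choose $\chi_i$ so that $\lambda_P(\chi_i)$ is the symbol of Lemma \ref{lem:symbols}(2). By Lemma \ref{lem:symbols}(3) there is a symbol of charge $|x-2|$ with the same mass and the same core. It has the same parity, since $\nu(|x-2|)=\nu(x)$ for every charge $x\geq1$.

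Substitute this symbol for $\lambda_P$ and keep the rest of the family. By Theorem \ref{thm:FS}(1), some character with this new family lies in the block of $\chi_i$. So $\fd$ is linked to an $\ell$-regular datum in which $x_\fe$ has dropped to $|x-2|<x$, and all other charges are unchanged. By Proposition \ref{prop:constant} the active ends are unchanged. Repeating this, we reach a reduced datum.

\emph{Step 2: the flip at an active end of type D fixes the class of $\fd$.} Let $\fe=(i,P)$ be such an end. By \eqref{eq:flip}, it suffices to find a datum in the class of $\fd$ with $x_\fe=0$. We may assume that $\fd$ is reduced and that $x_\fe=1$. The orbit $O$ of $P$ is not rigid, and its ends of finite length have charge at most $1$. So $r_O+2>m_\fe$, by \eqref{eq:equalm}.

As in Step 1, choose $\chi_i$ so that removing a cohook from $\lambda_P(\chi_i)$ leaves a symbol $\lambda'$ of charge $0$. Let $Q$ be the minimal polynomial of the product of the root of $P$ with a primitive $\ell$-th root of unity. It lies over $P$, has degree $2m_\fe$, and is self-dual of type A. Replace $\lambda_P$ by $\lambda'$, and let $\lambda_Q$ be the symbol of charge $\frac34$ with no boxes, which has mass $\frac12$ and parity $1$. This changes neither $M_P$, nor $\pi_P$, nor the core at $P$. By Theorem \ref{thm:FS}(1), $\fd$ is linked to a datum with $x_\fe=0$.

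\emph{Step 3: conclusion.} We may assume that $\fd$ and $\fd'$ are both reduced. Their charges agree at the frozen ends by hypothesis, and at the active ends because the parities agree. The masses then show that the $r_O$ agree. Hence $\fd'=\sigma\fd$ for some $\sigma\in\Sigma_1\times\Sigma_2$.

Write $\sigma$ as a product of distinct flips and of twists by $\det$ in odd orthogonal towers. A flip at a frozen end of non-zero charge cannot occur, since the signed charges agree. A flip at a frozen end of charge zero fixes $\fd$. A flip at an active end fixes the class of $\fd$, by Step 2. Flips preserve $\omega$, and each twist in an odd orthogonal tower negates it. So either there is no such twist, and $\fd'\sim\fd$, or there are two. In the second case both towers are odd orthogonal, so $G\neq G^+$ and $\fd'\sim\fd\otimes\det$.
\end{proof}

\subsection{Special orthogonal groups}
If $G\neq G^+$ and $\dim V$ is odd, then $G^+=G\times\{\pm1\}$, so $G^+$-conjugate blocks are equal. The next result completes the classification.

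\begin{proposition}\label{prop:SO}
Let $G=\SO(V)$ with $\dim V$ even. A $G^+$-orbit of depth zero blocks has two elements if both towers are even orthogonal and $M_{\{P\}}=0$ for each $\ell$-regular $P\in\{X-1,X+1\}$. Otherwise it has one element.
\end{proposition}

\begin{proof}
Choose an $\ell$-regular datum $\fd$ for the orbit, and suppose that the condition fails. We show that the corresponding Bernstein component is $G^+$-stable, so that its block is too. If $r_{\{P\}}>0$ for some $P=X\pm1$, the inertial class is fixed by the reflection which inverts one of the corresponding factors $\GL_1(F)$. Otherwise the towers are odd orthogonal, or some charge of type D is non-zero. Then $\rho_i\otimes\det\not\simeq\rho_i$ for some $i$. So $\rho_1\otimes\rho_2$ is irreducible on the subgroup of determinant one, and the inertial class is again $G^+$-stable.

Suppose now that the condition holds. Then $G$ splits over an unramified extension. By \cite{Lan1}, the depth zero category is a product indexed by the restrictions of Langlands parameters to the prime-to-$\ell$ part of inertia. This invariant is the conjugacy class, in the dual group $\SO_{\dim V}$, of the $\ell$-regular part of the semisimple label. Here that element has no eigenvalue $\pm1$, so its class is moved by the outer automorphism. Hence $G^+$ moves the block.
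\end{proof}

\begin{corollary}
Suppose that $\ell$ is odd and that the cardinality of the residue field of $F_0$ has odd order modulo $\ell$. Then every depth zero block of $G$ contains exactly one $\ell$-regular Bernstein component.
\end{corollary}

\begin{proof}
All the lengths are infinite, so all ends are frozen. An $\ell$-regular datum is then determined by its $\ell$-invariant, up to a twist by $\det$ when both towers are odd orthogonal. For even special orthogonal groups, the proof of Proposition \ref{prop:SO} shows that an $\ell$-regular component is $G^+$-stable if and only if its block is.
\end{proof}

\begin{remark}
Take $G=\Sp_{2n}(F)$, with $q$ of even order $d$ modulo $\ell$. A unipotent component has charges $s+\frac12$ and $s'+\frac12$ at the ends of $\{X-1\}$, and $r=n-s(s+1)-s'(s'+1)$. These ends are active if and only if $r+2\max(s,s')\geq d/2$. The components which satisfy this inequality lie in one block, and each of the others is a block by itself. This is the result of \cite{Lan3}.
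\end{remark}

\subsection{Positive depth}
A twisted Levi subgroup of $G$, and likewise the centralizer $G_\beta$ attached to an endo-parameter in \cite{HKSS}, is a direct product of groups over finite extensions of $F_0$. Each factor is either an inner form of a general linear group or a group of the kind treated above. By \cite[Theorem 7.7]{HKSS}, a depth zero block of a product is a tuple of depth zero blocks of its factors. The blocks of the general linear factors are given by the inertial classes of supercuspidal supports modulo $\ell$, by \cite{Vig,SS}. So Theorem \ref{thm:main} and Proposition \ref{prop:SO} classify the depth zero blocks of all these groups.

\begin{theorem}\label{thm:depth}
\begin{enumerate}
\item Suppose that $p$ does not divide the order of the absolute Weyl group of $G$. The blocks of $G$ are in bijection with the triples $(\phi,I,b)$. Here $\phi$ is a wild inertia parameter, $I$ is a class of embeddings as in \cite{DF}, with twisted Levi subgroup $G_{\phi,I}$, and $b$ is one of the depth zero blocks of $G_{\phi,I}$ classified above.
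\item Let $p$ be any odd prime, and let $\mathfrak t$ be an endo-parameter which admits a family of beta extensions over $\Zl$ with full intertwining, in the sense of \cite{HKSS}. The blocks of $G$ with endo-parameter $\mathfrak t$ are in bijection with the depth zero blocks of $G_\beta$ classified above.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), the main theorem of \cite{DF} writes $\Rep_{\Zl}(G)$ as a product of categories indexed by the pairs $(\phi,I)$, and gives an equivalence of each factor with the depth zero category of $G_{\phi,I}$. In case (2), the bijection is \cite[Theorem 7.15]{HKSS}.
\end{proof}

Skodlerack and Ye \cite{SY} have recently constructed compatible families of beta extensions. We have not checked that their families satisfy the hypothesis in (2).

\section{The centre modulo $\ell$}\label{sec:centre}

In this section $G=\Sp_6(F)$, and $\ell$ is an odd prime dividing $q^2+1$. Such a prime exists for every odd $q$. Theorem \ref{thm:C} follows from the next statement, because the map from $\fZ_{W(\Fl)}(G)_0$ to $\fZ_{\Fl}(G)_0$ factors through $\fZ_{\Zl}(G)_0$.

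\begin{theorem}\label{thm:centre}
The reduction map $\fZ_{\Zl}(G)_0\to\fZ_{\Fl}(G)_0$ is not surjective.
\end{theorem}

\subsection{A block containing a cycle}
Both towers are symplectic. Put $P=X+1$ and $\zeta=\tau_P$. The two ends of $\{P\}$ have type D and length $2$. Let $\omega^\pm$ be the cuspidal characters of $\SL_2(k)$ with $c_P=\pm1$. For $Q$ of degree $4$ over $P$, let $\rho_Q$ be the cuspidal character of $\Sp_4(k)$ with $x_Q=\frac34$. By \eqref{eq:flip}, the flip $\sigma_P=\delta$ exchanges the $\omega^\pm$ and fixes each $\rho_Q$.

Let $\mathscr B$ be the set of data with $M_{\{P\}}=3$ and with parity $1$ at both ends of $\{P\}$. By Proposition \ref{prop:constant} it is a union of blocks; let $e_{\mathscr B}\in\fZ_{\Zl}(G)_0$ be its idempotent. It consists of
\begin{itemize}
\item four non-supercuspidal components, with $\rho_1,\rho_2\in\{\omega^\pm\}$ and $r_{\{P\}}=1$;
\item the supercuspidal components with $(\rho_1,\rho_2)=(\rho_Q,\omega^\pm)$ or $(\omega^\pm,\rho_Q)$.
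\end{itemize}
The supercuspidals link the four other components in a cycle, changing one sign at a time.

\begin{lemma}\label{lem:S}
The $\ell$-block of $\Sp_4(k)$ which contains the constituents of $R(\zeta\otimes\omega^+)$ contains a simple cuspidal $\Fl$-module $S_1$ with $\delta S_1\not\simeq S_1$.
\end{lemma}

\begin{proof}
Write $R(\zeta\otimes\omega^+)=\chi'+\chi''$ with $\chi''(1)=q^2\chi'(1)$. By Theorem \ref{thm:FS}(1), the blocks of $\chi'$ and $\chi''$ are $\Sigma$-conjugate to the block of the $\rho_Q$. That block is $\delta$-stable, so it contains all these characters. It has cyclic defect, since the Sylow $\ell$-subgroups of $\Sp_4(k)$ are cyclic.

The order of $\GL_1(k)\times\SL_2(k)$ is prime to $\ell$, so $\chi'+\chi''$ is the character of a projective module. This module is indecomposable, since neither constituent has defect zero. Its simple quotient $S_0$ is non-cuspidal and occurs in the reductions of both $\chi'$ and $\chi''$.

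The Harish-Chandra restriction of $\chi''$ to $\GL_1(k)\times\SL_2(k)$ is $\zeta\otimes\omega^+$, and its restriction to $\GL_2(k)$ is zero. So the reduction of $\chi''$ has exactly one non-cuspidal composition factor, namely $S_0$. As $\dim S_0\leq\chi'(1)<\chi''(1)$, it also has a cuspidal factor $S_1$.

Now $\delta$ acts on the Brauer tree of the block and fixes the vertex of $\rho_Q$. It moves the vertex of $\chi''$, since the reductions of $\chi''$ and $\delta\chi''$ have different Harish-Chandra restrictions. If it fixed the edge $S_1$, it would have to invert that edge. An automorphism of a tree which fixes a vertex inverts no edge.
\end{proof}

\subsection{A central element which does not lift}
Choose $L$ with $\sG_L=K_L/K_L^1=\Sp_4(k)\times\SL_2(k)$, and let $x$ be the corresponding vertex of the building. For an $\Fl[\sG_L]$-module $S$, put
\[
f_S=\sum_{g\in\sG_L}\tr(g^{-1}\mid S)\,g,
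\]
a central element of $\Fl[\sG_L]$. From now on $S=S_1\otimes\overline\omega^+$, where the bar denotes reduction modulo $\ell$. This module is simple and cuspidal.

The element $f_S$ acts on any smooth $\Fl$-representation of $G$, through the projection onto the $K_L^1$-fixed vectors. By conjugation we obtain an operator $f_y$ for each vertex $y$ in the $G$-orbit of $x$. Let $y'\neq y$ be another vertex, of any type. The image of $G_{y',0+}\cap G_y$ in $G_y/G_{y,0+}$ is the unipotent radical of a proper parabolic subgroup. As $S$ is cuspidal, $f_y$ kills every vector fixed by $G_{y',0+}$.

A depth zero representation is spanned by such vectors as $y'$ varies. So the sum
\[
\Theta=\sum_{y\in G\cdot x}f_y
\]
is finite on each vector. It commutes with $G$ and with all morphisms, and so defines an element of $\fZ_{\Fl}(G)_0$.

\begin{proof}[Proof of Theorem \ref{thm:centre}]
Conjugation by similitudes gives an action of $F^\times/F^{\times2}$ on the centres, and it preserves $\mathscr B$. Let $u$ be the class of a non-square unit, and $w$ the class of a uniformizer. Then $u$ can be represented by an element which fixes $x$ and acts as $\delta$ on both factors of $\sG_L$, while $w$ exchanges the two towers. Put
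\[
\Delta=(1+u)(1-w).
\]
Suppose that $z\in\fZ_{\Zl}(G)_0$ reduces to $\Theta$, and put $z'=e_{\mathscr B}\,\Delta z$.

We first show that $z'$ vanishes on the four non-supercuspidal components in $\mathscr B$. Their cuspidal supports have the form $\chi\otimes\pi_{a,b}$ on $F^\times\times\Sp_4(F)$, where $a,b\in\{\pm\}$ and $\pi_{a,b}$ is induced from $\omega^a\otimes\omega^b$. The classes $u$ and $w$ have representatives which normalize this Levi subgroup and centralize $F^\times$. We have $u\pi_{a,b}=\pi_{-a,-b}$. Since $w$ is an involution which exchanges the towers, $w\pi_{a,b}$ is $\pi_{b,a}$ or $\pi_{-b,-a}$. In every case
\[
\{w\pi_{a,b},uw\pi_{a,b}\}=\{\pi_{a,b},u\pi_{a,b}\},
\]
so $\Delta z$ vanishes at $\chi\otimes\pi_{a,b}$.

Hence, for an irreducible character $\psi$ of $\sG_L$, the element $z'$ acts on $\ind_{K_L}^G\psi$ by zero, unless $\psi=\rho_Q\otimes\omega^\pm$. In that case $\ind_{K_L}^G\psi$ is irreducible and $z'$ acts by a scalar. Let $\mathbf 1$ be the characteristic function of $K_L^1$ in $\ind_{K_L^1}^G\Zl$. It follows that $z'\mathbf 1$ lies in $\Zl[\sG_L]$, and that it is a $\Ql$-linear combination of the central idempotents of the characters $\rho_Q\otimes\omega^\pm$. In particular $z'\mathbf 1$ is invariant under the automorphism $\delta\times1$ of $\sG_L$.

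We now compute the reduction of $z'\mathbf 1$, which is $e_{\mathscr B}(\Delta\Theta)\mathbf 1$. The elements $w\Theta$ and $uw\Theta$ are sums over the vertices with reductive quotient $\SL_2(k)\times\Sp_4(k)$. These are not in the $G$-orbit of $x$, so both elements kill $\mathbf 1$. The modules $S$ and $uS$ lie in blocks of $\sG_L$ whose data belong to $\mathscr B$. Therefore the reduction of $z'\mathbf 1$ is
\[
f_{S_1\otimes\overline\omega^+}+f_{\delta S_1\otimes\overline\omega^-}.
\]
The automorphism $\delta\times1$ carries this to $f_{\delta S_1\otimes\overline\omega^+}+f_{S_1\otimes\overline\omega^-}$. By Lemma \ref{lem:S}, the four simple modules which appear are pairwise non-isomorphic, so their trace functions are linearly independent over $\Fl$. Thus the reduction of $z'\mathbf 1$ is not invariant under $\delta\times1$. This is a contradiction, so $\Theta$ does not lift.
\end{proof}

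\newcommand{\W}{\mathcal W}

\end{document}
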